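# Vortices of rotating attractive Bose–Einstein condensates: none in round harmonic traps, infinitely many in elliptic ones

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine whether ground states of the planar attractive Gross–Pitaevskii energy in a rotating harmonic trap have vortices, for every subcritical coupling and every subcritical nonzero rotation speed. In an isotropic trap they have none. In an anisotropic trap every ground state has infinitely many. Near the collapse threshold $a^*$, the first vortex lies at distance of exact order $(a^*-a)^{-1/4}$. The isotropic result comes from a general symmetry theorem, which also shows that ground states of the planar nonlinear Schrödinger equation in a constant magnetic field of any strength are radial up to magnetic translations.

## 1. Introduction

Let $V$ be a trap rotating at speed $\Omega>0$. Put $b=\Omega/2$, $x^\perp=(-x_2,x_1)$ and $W=V-b^2|x|^2$. A *ground state* is a minimizer, under $\|u\|_2=1$, of
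$$\mathcal E(u)=\mathcal T(u)+\int_{\mathbb R^2}W|u|^2-\frac a2\int_{\mathbb R^2}|u|^4,\qquad \mathcal T(u)=\int_{\mathbb R^2}|(\nabla-ibx^\perp)u|^2 .$$
Let $Q$ be the positive radial decaying solution of $-\Delta Q+Q=Q^3$, and let $a^*=\|Q\|_2^2$. Ground states exist when
$$V=x_1^2+\Lambda^2x_2^2,\qquad 0<\Omega<\Omega^*:=2\min\{1,\Lambda\},\qquad 0<a<a^*. \tag{1.1}$$
They do not exist if $\Omega>\Omega^*$, or if $\Omega<\Omega^*$ and $a\ge a^*$ [GLY].

The basic question is whether ground states have vortices anywhere in the plane, including where the density is small. For repulsive condensates this question was raised by Pitaevskii, and absence of vortices at low rotation in radial traps was proved in [AJR].

**Previous results.** For attractive condensates, absence of vortices was known in perturbative regimes.

- For $\Lambda=1$, Guo, Luo and Yang [GLY] proved it for $a$ close to $a^*$. For radial traps, see [GLP] for small $\Omega$ and [AGLM] for small coupling.
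- For $\Lambda\ne1$ and $a$ close to $a^*$, Guo [G] proved that there are no vortices in $|x|\le C(a^*-a)^{-1/12}$. The rest of the plane was left open.
- The case $W=0$ is the magnetic problem of Esteban and Lions [EL]. Bonheure, Nys and Van Schaftingen [BNV] proved radial symmetry for weak fields. For arbitrary fields, symmetry was left open by Dolbeault, Esteban, Laptev and Loss [DELL].

**New results.** A *vortex* is an isolated zero of nonzero degree. Let $\mathcal V(u,R)$ be the sum of the positive degrees of the vortices of $u$ in $|x|<R$.

**Theorem 1.** *Assume (1.1), and let $u$ be any ground state.*

1. *If $\Lambda=1$, then $u$ is positive and radial up to a constant phase.*
2. *If $\Lambda\neq1$, then the zeros of $u$ are isolated and $\liminf_{R\to\infty}R^{-2}\,\mathcal V(u,R)>0$. In particular, $u$ has infinitely many vortices.*

Thus any anisotropy, however small, produces vortices at any rotation speed. The effect is nonlinear, since for $a=0$ the ground state is a Gaussian without zeros. We also find the optimal exponent in Guo's theorem.

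**Theorem 2.** *Fix $\Lambda\ne1$ and $0<\Omega<\Omega^*$. There are $c,C>0$ such that, for all $a<a^*$ close enough to $a^*$, every ground state satisfies*
$$u(x)\neq0\quad\text{for }|x|\le c(a^*-a)^{-1/4},\qquad \mathcal V(u,R)\ge cR^2\quad\text{for }R\ge C(a^*-a)^{-1/4}.$$

The first part of Theorem 1 is a special case of the following result.

**Theorem 3.** *Let $W\ge0$ be smooth, radial and nondecreasing in $|x|$. Let $b,c_0>0$, $1<s<\infty$ and $j\ge1$. Suppose that $u$ minimizes*
$$\mathcal F(u)=\mathcal T(u)+\int W|u|^2-c_0\big\||u|^2\big\|_s^{\,j}$$
*under $\|u\|_2=1$. Then, up to a constant phase,*
$$u(x)=e^{ibx_0^\perp\cdot x}\,\psi(|x-x_0|),$$
*where $\psi$ is positive and strictly decreasing. If $W$ is not constant, then $x_0=0$.*

The choice $s=j=2$ gives $\mathcal E$, and includes the critical speed for $\Lambda=1$. The choice $W=0$, $j=1$ covers the optimizers of the sharp inequalities
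$$\mathcal T(u)+\alpha\|u\|_2^2\ge c_0\|u\|_{2s}^2,\qquad \alpha>-2b,$$
and so settles the planar symmetry question of [DELL]. When $W$ is not monotone, giant vortices can occur [CGL]. We do not treat repulsive interactions, non-harmonic anisotropic traps, or the critical speed for $\Lambda\ne1$.

**Method.** Section 2 proves Theorem 3 by rearrangement. Sections 3 and 4 show that every ground state in an anisotropic trap is a *positive mixture of complex Gaussians*, with parameters in an explicit polyhedron. Section 5 uses this to continue $u$ to a holomorphic disc in $\mathbb C^2$ attached to the real plane. The complex zeros on that disc force real vortices. Section 6 completes the proof of Theorem 2.

## 2. Radial traps: proof of Theorem 3

We use an idea from Erdős's magnetic Faber–Krahn inequality [E]: superlevel sets of $|u|$ contain no zeros, so the circulation around them is determined by their area.

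By the Euler–Lagrange equation, Kato's inequality and elliptic regularity, $u\in C^2$ and $\rho=|u|$ tends to $0$ at infinity. Let $\rho_*$ be the symmetric decreasing rearrangement of $\rho$, and put
$$U=W-c_1\rho_*^{2s-2},\qquad c_1=jc_0\|\rho^2\|_s^{\,j-s}.$$
This potential is continuous, radial, nondecreasing and nonconstant. Let $\psi>0$ be the normalized ground state of $-\Delta+b^2|x|^2+U$, with eigenvalue $E$. It is radial. Write $r=|x|$ and $y=-\psi'/\psi$.

**Step 1: $y>br$ for $r>0$.** With $\phi=e^{-br^2/2}$, the function $J=r(\psi'\phi-\psi\phi')$ satisfies
$$J'=r(U+2b-E)\psi\phi,\qquad J(0)=0,\qquad J\in L^1(0,\infty).$$
Hence the nondecreasing, nonconstant function $U+2b-E$ takes both signs. So $J$ first decreases and then increases to $0$. It is therefore negative on $(0,\infty)$, which is the claim.

**Step 2: $\mathcal T(u)+\int U\rho_*^2\ge E$.** Put $\theta_0(r)=br/y(r)\in(0,1)$. For $0<t<\max\rho$, let $\theta(t)$ be the value of $\theta_0$ at the radius of the disc $\{\rho_*>t\}$. Set $\theta=0$ elsewhere. Then $\theta(\rho_*)=\theta_0$ wherever $\rho_*'\ne0$. Define
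$$\Theta(t)=\int_0^t t'\theta(t')\,dt',\qquad \Phi(t)=\int_0^t\sqrt{1-\theta(t')^2}\,dt'.$$

On $\{\rho>0\}$ let $v=\operatorname{Im}(\nabla u/u)-bx^\perp$. There $\operatorname{div}v^\perp=2b$, and $\mathcal T(u)=\int|\nabla\rho|^2+\rho^2|v|^2$. Integration by parts gives
$$-\int\rho\,\theta(\rho)\nabla\rho\cdot v^\perp=2b\int\Theta(\rho)=2b\int\Theta(\rho_*)=\int br\theta_0\rho_*|\rho_*'| .$$
To justify this, first replace $\theta$ by $\theta1_{t>\varepsilon}$, so that $\Theta(\rho)$ has compact support in $\{\rho>0\}$, and then let $\varepsilon\to0$.

Completing a square and applying the Pólya–Szegő inequality to $\Phi(\rho)$, we obtain
$$\begin{aligned}\mathcal T(u)&=\int|\rho v^\perp+\theta(\rho)\nabla\rho|^2+\int|\nabla\Phi(\rho)|^2+2\int br\theta_0\rho_*|\rho_*'|\\&\ge\int\Big[(1-\theta_0^2)|\rho_*'|^2+2br\theta_0\rho_*|\rho_*'|\Big].\end{aligned}\tag{2.1}$$
The last integrand does not increase if $\rho_*$ is replaced by the compactly supported function $h=(\rho_*-\varepsilon)_+$. Since $br=\theta_0y$, it then equals
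$$(1-\theta_0^2)(h'+yh)^2-y(h^2)'-(y^2-b^2r^2)h^2 .$$
The equation for $\psi$ reads $r^{-1}(ry)'=y^2-b^2r^2-U+E$. Dropping the square and integrating by parts gives $\mathcal T(u)\ge\int(E-U)h^2$. Now let $\varepsilon\to0$.

**Step 3: equality.** By Step 2, the inequality $\int W\rho^2\ge\int W\rho_*^2$, and convexity,
$$\mathcal F(u)\ge\mathcal T(\psi)+\int W\psi^2-\Big[c_0\|\rho_*^2\|_s^{\,j}+c_1\int\rho_*^{2s-2}(\psi^2-\rho_*^2)\Big]\ge\mathcal F(\psi).$$
Since $u$ is a minimizer, every inequality used is an equality.

Equality in the convexity step requires equality in Hölder's inequality, so $\rho_*=\psi$. By Step 1, $\Phi(\psi)$ has no critical point away from the origin. The Brothers–Ziemer theorem [BZ] on equality in the Pólya–Szegő inequality now gives $\rho=\psi(|x-x_0|)$ for some $x_0$.

The first integral in (2.1) vanishes, so $v^\perp=b(x-x_0)$. Thus the phase of $u$ has gradient $bx_0^\perp$. Finally, $\psi$ is strictly decreasing, so for nonconstant $W$ the equality $\int W\rho^2=\int W\psi^2$ forces $x_0=0$. ∎

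## 3. Gaussians in an anisotropic trap

From now on assume (1.1) with $\Lambda\neq1$. After a rotation by $\pi/2$ if necessary, the linear part of $\mathcal E$ is the quadratic form of
$$H=-(\nabla-ibx^\perp)^2+px_1^2+qx_2^2,\qquad 0<p<q .$$
Unless stated otherwise, constants depend only on $p,q,b$.

### 3.1 Two operations

For $M=(\alpha,\beta,\gamma)\in\mathbb R^3$ and $\ell\in\mathbb R^2$, put
$$M[x]=\tfrac12\alpha x_1^2+\tfrac12\beta x_2^2-i\gamma x_1x_2,\qquad \Gamma_{M,\ell}(x)=e^{-M[x]+i\ell_1x_1+\ell_2x_2},\qquad\Gamma_M=\Gamma_{M,0}.$$

The first operation is the *product*. The function $\Gamma_{M^1,\ell^1}\Gamma_{M^2,\ell^2}\overline{\Gamma_{M^3,\ell^3}}$ is again of the form $\Gamma_{M,\ell}$. Its parameters are the sums of those of the factors, with the signs of $\gamma^3$ and $\ell^3_1$ reversed.

The second operation is the *flow*. Substitution shows that $e^{-tH}\Gamma_{M,\ell}=A(t)\Gamma_{M(t),\ell(t)}$, where $A(0)=1$ and
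$$\begin{aligned}\tfrac12\dot\alpha&=p+(b-\gamma)^2-\alpha^2,&\tfrac12\dot\ell_1&=-\alpha\ell_1-(b-\gamma)\ell_2,\\ \tfrac12\dot\beta&=q+(b+\gamma)^2-\beta^2,&\tfrac12\dot\ell_2&=-(b+\gamma)\ell_1-\beta\ell_2,\\ \tfrac12\dot\gamma&=\beta(b-\gamma)-\alpha(b+\gamma),\qquad&\dot A&=(\ell_2^2-\ell_1^2-\alpha-\beta)A.\end{aligned}\tag{3.1}$$
In particular $A(t)>0$.

Introduce
$$\sigma=\alpha+\beta,\quad d=\beta-\alpha,\quad d_\pm=d\pm2\gamma,\quad w_\pm=\alpha\pm(b-\gamma),\quad \ell_\pm=\ell_1\mp\ell_2,$$
the column vectors $w=(w_+,w_-)^T$ and $\vec\ell=(\ell_+,\ell_-)^T$, and the matrices
$$\mathsf L(M)=\begin{pmatrix}2b-\sigma&d_+\\d_-&-2b-\sigma\end{pmatrix},\qquad \mathsf S(M)=\begin{pmatrix}-d_+&\sigma\\ \sigma&-d_-\end{pmatrix}.$$
With $K=\sqrt{2(p+q+2b^2)}$, the equations (3.1) give
$$\begin{gathered}\dot\sigma=K^2-\sigma^2-d_+d_-,\qquad \dot d_\pm=2(q-p)-2(\sigma\mp2b)d_\pm,\\ \dot w=\mathsf Lw+2p\,(1,1)^T,\qquad \tfrac{d}{dt}\vec\ell=\mathsf L\vec\ell .\end{gathered}\tag{3.2}$$
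For two solutions $M,M'$, the first line shows that $\mathsf D=\mathsf S(M)-\mathsf S(M')$ satisfies
$$\dot{\mathsf D}=\mathsf L(M)\mathsf D+\mathsf D\,\mathsf L(M')^T.\tag{3.3}$$

Define $\kappa\in(0,1)$ by $\kappa/\sqrt{1-\kappa^2}=2b/(\sqrt p+\sqrt q)$. The flow has the fixed point $M_0$ given by
$$\alpha_0=\sqrt{\frac p{1-\kappa^2}},\qquad\beta_0=\sqrt{\frac q{1-\kappa^2}},\qquad b-\gamma_0=\kappa\alpha_0,\qquad b+\gamma_0=\kappa\beta_0 .$$
We write $\sigma_0=\alpha_0+\beta_0$ and $d_0=\beta_0-\alpha_0>0$.

### 3.2 A contraction

Let
$$\mathcal P=\{M:\ \alpha>0,\ d_\pm\ge0,\ w_\pm\ge0\}.$$
This set contains $M_0$. On it, $2|\gamma|\le d<\beta$ and $w_\pm\le2\alpha\le\sigma$.

For $\omega=(M,\ell,M')\in\mathcal P\times\mathbb R^2\times\mathcal P$, let the *defect* $\Xi(\omega)\in[0,\infty]$ be the infimum of all $\xi\geq0$ such that, entry by entry,
$$|\vec\ell\,|\le\xi\,w(M),\qquad|\mathsf S(M)-\mathsf S(M')|\le\xi\,w(M)\,w(M')^T .$$
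It measures the distance from $\Gamma_{M,\ell}$ to $\Gamma_{M'}$. Products and the flow act on $(M,\ell)$ and on $M'$ separately.

**Lemma 4.** *The set $\mathcal P$ is invariant under products and under the forward flow. Moreover:*

1. *For each $\tau>0$ there is a compact set $\mathcal K_\tau\subset\mathcal P\cap\{w_\pm>0\}$ containing $M(t)$ for all $M\in\mathcal P$ and $t\ge\tau$.*
2. *The defect of a product is at most the largest defect of its factors.*
3. *$\Xi(\omega(t))\le\vartheta(t)\,\Xi(\omega)$, where $\vartheta(t)=\exp\big(-\int_0^t\frac{2p\,ds}{K+1/s}\big)$.*
4. *$M(t)\to M_0$ as $t\to\infty$, uniformly in $M\in\mathcal P$.*

*Proof.* By (3.2), the flow preserves $d_\pm\ge0$. Thus $\mathsf L$ has nonnegative off-diagonal entries, its propagator $\mathsf U(t)$ has nonnegative entries, and $w_\pm>0$ for $t>0$.

The inequality $\dot\sigma\le K^2-\sigma^2$ gives global existence and $\sigma(t)\le K+1/t$. Together with $\dot w_\pm\ge2p-(\sigma+2b)w_\pm$, this proves (1).

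In a product, $\sigma$ is additive and
$$d_\pm=d^1_\pm+d^2_\pm+d^3_\mp,\qquad w_\pm=w_\pm^1+w_\pm^2+w^3_\mp,\qquad \ell_\pm=\ell_\pm^1+\ell_\pm^2-\ell_\mp^3 .$$
This proves invariance under products, and (2).

Since $w_\pm\le K+1/t$, we have $(\frac d{dt}-\mathsf L)(\vartheta w)\ge0$. Hence $\mathsf U(t)w(0)\le\vartheta(t)w(t)$. Now (3) follows from $\vec\ell(t)=\mathsf U\vec\ell(0)$ and $\mathsf D(t)=\mathsf U\mathsf D(0)\mathsf U'^T$, where $\mathsf U'$ is the propagator for $M'$.

Finally, the defect of $(M(1),0,M_0)$ is uniformly bounded by (1). So (3) gives (4). ∎

### 3.3 An invariant polyhedron

Write $N=M-M_0=(X,Y,Z)$. Put $k=\sqrt{\beta_0/\alpha_0}$, $r_0=\sqrt{\alpha_0\beta_0}$ and
$$E=kX-Y/k,\qquad E_\pm=E\pm2Z,\qquad F=kX+Y/k .$$
Let $\lambda>0$ solve $\kappa\alpha_0\lambda^2+d_0\lambda=2\kappa\beta_0$. Evaluating the left side at $\kappa$ and at $2$ shows that $\kappa<\lambda<2$. Define
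$$\mathcal M=\{M\in\mathcal P:\ \beta\ge\sqrt q,\ \ E_\pm\ge0,\ \ F\ge0,\ \ Y\ge\lambda Z\}.$$
On $\mathcal M$ we have $|Y|\le k^2X$, $|Z|\le kX$ and $d\geq0$. Hence
$$|N|\le CX,\qquad Y\ge X-d_0,\qquad Y\ge\lambda Z.\tag{3.4}$$
In particular $\alpha\ge\alpha_0$, and $\mathcal M$ is a closed convex polyhedron containing $M_0$.

**Lemma 5.** *The set $\mathcal M$ is invariant under the forward flow and under products. Products of elements of $\mathcal M$ satisfy $X\ge2\alpha_0$.*

*Proof.* Let $D=XY+Z^2=\frac14(F^2-E_+E_-)$. The equations (3.1) become
$$\begin{aligned}\tfrac12\dot X&=-2\alpha_0(X+\kappa Z)-(X+Y)X+D,\\ \tfrac12\dot Y&=-2\beta_0(Y-\kappa Z)-(X+Y)Y+D,\\ \tfrac12\dot Z&=\kappa(\alpha_0Y-\beta_0X)-\sigma_0Z-(X+Y)Z .\end{aligned}$$
Equivalently,
$$\tfrac12\dot E_\pm=-(\sigma\pm2\kappa r_0)E_\pm+d_0F+\frac{d_0}{r_0}D,\qquad \tfrac12\dot F=-\sigma F+d_0E+\frac{\sigma_0}{r_0}D.\tag{3.5}$$

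By Nagumo's criterion, it suffices to check that at each point of $\mathcal M$, each active constraint has nonnegative derivative. For $d_\pm$, $w_\pm$ and $\beta-\sqrt q$, this is immediate from (3.1) and (3.2). There are three other cases.

- If $E_+=0$ or $E_-=0$, then $D=F^2/4\ge0$, and (3.5) gives the claim.
- If $F=0$, then $D\ge-E^2/4$ and $\sigma_0E/(2r_0)=X-Y\le d_0$. Hence $\frac12\dot F\ge d_0E/2\ge0$.
- If $Y=\lambda Z$, the definition of $\lambda$ gives
$$\tfrac12(\dot Y-\lambda\dot Z)=Z^2+X(\lambda\kappa\beta_0+Y).$$
This is nonnegative, because $Y\ge\sqrt q-\beta_0\ge-\kappa^2\beta_0$ and $\lambda>\kappa$.

For a product,
$$N=(2\alpha_0,2\beta_0,0)+N^1+N^2+(X^3,Y^3,-Z^3).$$
The first summand has $E_\pm=0$ and $F>0$. So the only constraint needing attention is $Y\ge\lambda Z$. It holds because
$$2\beta_0+Y^3+\lambda Z^3=(\beta_0-\lambda\gamma_0)+(\beta^3+\lambda\gamma^3)>0,$$
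by $\lambda<2$ and the bound $2|\gamma|<\beta$ on $\mathcal P$. ∎

The next lemma is the source of the vortices. Along the flow, a product eventually decays more slowly on the $x_2$-axis than $\Gamma_{M_0}$ does.

**Lemma 6.** *There are $\delta,T_1>0$ with the following property. If $M\in\mathcal M$ and $X\ge2\alpha_0$, then $Y(t)\le-\delta$ on a subinterval of $[0,T_1]$ of length $\delta$.*

*Proof.* In the coordinates $(E_+,E_-,F)$, the linearization $\mathsf J$ of (3.5) at $N=0$ has nonnegative off-diagonal entries. It is irreducible because $d_0>0$. With $\varpi=(d_0^2+4\kappa^2r_0^2)^{1/2}$, its positive eigenvector is
$$F=1,\qquad E_\pm=\frac{d_0}{\varpi\pm2\kappa r_0}.$$
For this vector $E=\varpi/d_0>1$, and so $Y=k(F-E)/2<0$.

By the Perron–Frobenius theorem, there are $T,c>0$ such that $Y(e^{T\mathsf J}N)\le-2c|N|$ whenever $E_\pm,F\ge0$. Fix a sufficiently small $\delta_1\in(0,2\alpha_0)$. The nonlinear flow then satisfies $Y(T)\le-c\delta_1$ for all initial data in $\mathcal M$ with $|N|=\delta_1$.

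By Lemma 4(4), every trajectory in the statement reaches $|N|=\delta_1$ within a fixed time. Since $\dot Y$ is uniformly bounded for $t\ge T$, the lemma follows. ∎

## 4. Ground states are Gaussian mixtures

Define the unitary transform
$$\tilde u(\eta,y)=(2\pi)^{-1/2}\int_{\mathbb R} e^{-i(\eta+by)x_1}\,u(x_1,y)\,dx_1 .$$
It turns $H$ into the real harmonic oscillator
$$\tilde H=-p\,\partial_\eta^2-\partial_y^2+(\eta+2by)^2+qy^2,$$
whose heat kernel is a strictly positive Gaussian. Also,
$$\tilde\Gamma_{M,\ell}=\alpha^{-1/2}\exp\Big(-\frac{(\eta+(b-\gamma)y-\ell_1)^2}{2\alpha}-\frac\beta2y^2+\ell_2y\Big)>0 .\tag{4.1}$$
Hence $\Gamma_{M_0}$ is the ground state of $H$, and $\inf\operatorname{spec}H=\sigma_0$.

Let $u$ be a ground state of $\mathcal E$. It solves $(H-\mu)u=f$ with $f=a|u|^2u$. By standard elliptic theory, it is a real-analytic Schwartz function. We have $\mu<\mathcal E(u)\le\sigma_0$ and $\langle u,Hu\rangle=2\mathcal E(u)-\mu$. Therefore
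$$\nu:=\sigma_0-\mu>0,\qquad\langle u,Hu\rangle\le\sigma_0+\nu,\qquad u=\int_0^\infty e^{\mu t}e^{-tH}f\,dt.\tag{4.2}$$

**Lemma 7.** *After multiplication by a constant phase, $\tilde u>0$. Moreover, the zeros of $u$ are isolated.*

*Proof.* The first argument is a variant of Fourier rearrangement [BL]. Define $v$ by $\tilde v=|\tilde u|$. Then $\langle v,Hv\rangle\le\langle u,Hu\rangle$. Also $\|v\|_4\ge\|u\|_4$, because
$$2\pi\|u\|_4^4=\int\|\tilde u(\cdot,y)*\tilde u(\cdot,y)\|_2^2\,dy.$$
So $v$ is a ground state and both inequalities are equalities.

The transform of $|v|^2v$ is a convolution in $\eta$ of nonnegative functions. Thus (4.2), applied to $v$, gives $|\tilde u|>0$ everywhere. Equality of the quadratic forms then forces the phase of $\tilde u$ to be constant.

Next, let $O$ be a component of $\{u\ne0\}$, and now let $v=u1_O/\|u1_O\|_2$. Testing the equation with $u1_O$ gives $\langle v,(H-a|u|^2)v\rangle=\mu$. Hence
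$$\mathcal E(v)=\mathcal E(u)-\frac a2\big\||v|^2-|u|^2\big\|_2^2 .$$
By minimality $|v|=|u|$, so $\{u\neq0\}$ is connected.

A proper real-analytic subset of the plane is a locally finite graph with an even number of edges at each vertex [S]. If $\{u=0\}$ had an edge, it would therefore contain a Jordan curve or a properly embedded line. Either would disconnect the dense set $\{u\ne0\}$. ∎

We fix this phase from now on.

**Theorem 8.** *There is a finite positive measure $m$ on $\mathcal M$ such that*
$$u(x)=\int_{\mathcal M}e^{-M[x]}\,dm(M)\qquad(x\in\mathbb R^2).\tag{4.3}$$
*It can be chosen so that, for every $\varepsilon>0$,*
$$m\{|N|\le\varepsilon\}\ge c_\varepsilon\,\nu e^{-C_\varepsilon\nu},\qquad m\{Y\le-\delta\}\ge c\,\nu e^{-C\nu}.\tag{4.4}$$
*The positive constants here do not depend on $a$ or $u$.*

In particular, $u$ is positive on both axes, and $|u|$ has its unique maximum at the origin.

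*Proof.* Call a positive measure $m$ on $\mathcal P\times\mathbb R^2\times\mathcal M$ a *representation* if
$$\tilde u=\int\tilde\Gamma_{M,\ell}\,dm(M,\ell,M')$$
pointwise. Integrating in $\eta$ shows that $m$ has mass $u(0)$, and that $u=\int\Gamma_{M,\ell}\,dm$ with absolute convergence. By (4.1) and Plancherel's theorem, the $L^2$ norm of a mixture of the $\Gamma_{M,\ell}$ is monotone in the measure. In Steps 1–4, constants may depend on $u$.

*Step 1: a representation exists.* For $t>0$ and $z'\in\mathbb R^2$, the Gaussian $e^{-t\tilde H}(\cdot,z')$ is a positive multiple of some $\tilde\Gamma_{M^\circ(t),\ell}$, where $M^\circ(t)$ does not depend on $z'$.

For small $\varepsilon$, the point $M_\varepsilon=(\varepsilon,1/\varepsilon,b)$ lies in $\mathcal P$. After normalization, $\tilde\Gamma_{M_\varepsilon}$ tends to the Dirac mass at $0$. Hence $M^\circ(t)=\lim_{\varepsilon\to0}M_\varepsilon(t)\in\mathcal K_t$. Since $\tilde f\ge0$, formula (4.2) gives a representation $m_0$, in which we set $M'=M_0$.

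*Step 2: iteration.* Given a representation $m_n$, let $\hat m_n$ be the image of $a\,m_n^{\otimes3}$ under the product. Let $m_{n+1}$ be the image of
$$e^{\mu t}A_\omega(t)\,dt\,d\hat m_n(\omega)$$
under $(t,\omega)\mapsto\omega(t)$, where $A_\omega$ is the amplitude in (3.1). By Lemmas 4 and 5, formula (4.2) and Tonelli's theorem, $m_{n+1}$ is a representation.

*Step 3: the defect disappears.* For $s>0$ put
$$u_{n,s}=\int_{\{\Xi>s\}}\Gamma_{M,\ell}\,dm_n,\qquad P_n(s)=\|u_{n,s}\|_2\le1 .$$
Let $B=3a\|u\|_\infty^2$ and $\tau=1/(2B)$. By Lemma 4(2), the mixture defined by $\hat m_n$ on $\{\Xi>s\}$ has norm at most
$$a\,\big\|2|u|^2u_{n,s}+u^2\overline{u_{n,s}}\big\|_2\le BP_n(s).$$
Recall that $\|e^{\mu t}e^{-tH}\|=e^{-\nu t}$. By Lemma 4(3), the times $t\le\tau$ contribute at most $\frac12P_n(s)$ to $P_{n+1}(s)$. The times $t>\tau$ contribute at most $(B/\nu)P_n(s/\vartheta(\tau))$.

There is a second bound for the times $t>\tau$. For these times $M,M'\in\mathcal K_\tau$. So for large $s$, the condition $\Xi>s$ forces $|\ell|\ge cs$, and the centre of the Gaussian (4.1) lies at distance at least $c's$ from the origin. At least half of the integral of that Gaussian lies in $\{|z|\ge c's\}$.

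The transform of this contribution therefore has $L^1$ norm at most $2\int_{|z|\ge c's}\tilde u$. It is also pointwise at most $\tilde u$, which is a Schwartz function. Its $L^2$ norm is thus bounded by a function $\chi(s)$ that is independent of $n$ and decays faster than any power of $s$. Altogether,
$$P_{n+1}(s)\le\tfrac12P_n(s)+\min\big\{\chi(s),\ (B/\nu)\,P_n(s/\vartheta(\tau))\big\}.$$
Let $P=\limsup_nP_n$. Then $P(s)\le2\chi(s)$ and $P(s)\le(2B/\nu)P(s/\vartheta(\tau))$. Since $\vartheta(\tau)<1$,
$$P(s)\le2(2B/\nu)^j\,\chi\big(s\,\vartheta(\tau)^{-j}\big)\longrightarrow0\qquad(j\to\infty).$$
So $P_n(s)\to0$ for every $s>0$.

*Step 4: passage to the limit.* Take any $\tau',s\in(0,1)$ and split $m_{n+1}$ into three parts.

- The times $t\le\tau'$ contribute at most $\tau'\|f\|_2$ in $L^2$.
- The part with $t>\tau'$ and $\Xi>s$ contributes at most $P_{n+1}(s)$.
- On the rest, $M,M'\in\mathcal K_{\tau'}$ and $|\ell|+|M-M'|\le C_{\tau'}s$. Replacing $\Gamma_{M,\ell}$ by $\Gamma_{M'}$ there costs at most $C'_{\tau'}s\,u(0)$ in $L^2$.

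Choose $\tau'$ small, then $s$ small, then $n$ large. This shows that $u$ is an $L^2$ limit of mixtures of the $\Gamma_{M'}$, $M'\in\mathcal M$, with masses at most $u(0)$. Take a vague limit of the measures along a subsequence. For $x_1\ne0$, the function $M'\mapsto\Gamma_{M'}(x)$ vanishes at infinity on $\mathcal M$, by (3.4). So (4.3) holds almost everywhere, and then everywhere by continuity.

*Step 5: lower bounds.* Apply Step 2 once more to this limit measure, with $\ell=0$ and $M'=M$. We may then take $m$ to be the image of $e^{\mu t}A_M(t)\,dt\,d\hat m(M)$ under the flow. Here $\hat m$ is carried by $\mathcal M\cap\{X\ge2\alpha_0\}$, and
$$f=\int\Gamma_M\,d\hat m,\qquad A_M(t)=\exp\Big(-\int_0^t\sigma\Big).$$
The norms $\|\Gamma_M\|_2$ are bounded on $\mathcal M$. By the spectral theorem, Jensen's inequality and (4.2),
$$\int A_M(1)\,d\hat m\ \ge\ c\|e^{-H}f\|_2\ \ge\ c\nu\|e^{-H}u\|_2\ \ge\ c\nu e^{-\sigma_0-\nu}.$$
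For $0\le t\le T$ we also have $e^{\mu t}A_M(t)\ge e^{-(\nu+K+1)T}A_M(1)$. The two bounds in (4.4) now follow from Lemma 4(4) and Lemma 6 respectively. ∎

## 5. Counting vortices

**Proposition 9.** *Let $u_n$ be ground states, with couplings $a_n$ and with $\nu_n$ as in (4.2). Suppose that $R_n\to\infty$ and*
$$\nu_n+|\log\nu_n|+|\log u_n(0)|=o(R_n^2).$$
*Then $\liminf_n R_n^{-2}\,\mathcal V(u_n,R_n)>0$.*

Taking $u_n=u$, and using Lemma 7, gives Theorem 1(2).

*Proof.* The hypothesis is preserved under passing to subsequences and under multiplying $R_n$ by a constant. It therefore suffices to prove $\mathcal V(u_n,C_1R_n)\ge cR_n^2$ along a subsequence. Here $c>0$ may depend on the sequence, while $C_1$ depends only on $p,q,b$.

By Theorem 8,
$$g_n(x):=\frac{u_n(x)}{u_n(0)\,\Gamma_{M_0}(x)}=\int e^{-N[x]}\,d\pi_n$$
for a probability measure $\pi_n$ on $\mathcal M$. The function $g_n$ has the same zeros and degrees as $u_n$. By (4.4), for large $n$ and uniformly for bounded real $r$,
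$$e^{-o(R_n^2)}\le g_n(rR_n,0)\le1,\qquad g_n(0,R_n)\ge e^{\delta R_n^2/3}.\tag{5.1}$$
The integral defines a holomorphic function on any open subset of $\mathbb C^2$ on which $\operatorname{Re}N[x]$ is bounded below uniformly over $\mathcal M$.

*Step 1: a large value off the axis.* By (3.4), there is $z_0\in(0,1)$ such that $\operatorname{Re}N[(z,1)]\ge-d_0/2$ for all complex $z$ with $|z|\le2z_0$. On that disc, $z\mapsto g_n(R_nz,R_n)$ is holomorphic and bounded by $e^{d_0R_n^2/2}$.

Consider the disc $|z|<z_0$ slit along $[z_1,z_0]$. The harmonic measure of the slit, seen from $0$, tends to $1$ as $z_1\downarrow0$. Fix $z_1>0$ small. By the two-constants theorem and (5.1), there are $z_n\in[z_1,z_0]$ with
$$|g_n(R_nz_n,R_n)|>e^{\delta R_n^2/4}.\tag{5.2}$$

*Step 2: a holomorphic disc.* For $z\in[z_1,z_0]$ and $y\in[0,1]$, let $\phi=\phi(z,y)=\arctan\frac{\lambda y}{2z}$. By (3.4),
$$\operatorname{Re}N[(z,y)]\ge\tfrac12z^2X-\tfrac12d_0$$
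and
$$\operatorname{Re}\big(e^{-i\phi}N[(z,y)]\big)=\tfrac12\cos\phi\,\big(z^2X+y^2(Y-\lambda Z)\big)\ge cX .$$
For $0\le\phi'\le\phi$, we can write $e^{-i\phi'}=s_1+s_2e^{-i\phi}$ with $s_1,s_2\ge0$ and $1\le s_1+s_2\le2$. Since $|N|\le CX$, there is $\varepsilon_0\in(0,1)$ with the following property. Whenever $x\in\mathbb C^2$ lies within distance $\varepsilon_0$ of $e^{-i\phi'/2}(z,y)$,
$$\operatorname{Re}N[x]\ge-d_0,\qquad\text{and}\qquad\operatorname{Re}N[x]\ge0\ \text{ if }\phi'=\phi .\tag{5.3}$$

Fix $L=6/\varepsilon_0$, and put
$$x_n(\zeta)=R_ne^{\zeta}\big(z_n,\ 1-\zeta^2/L^2\big),\qquad G_n=g_n\circ x_n .$$
The real curve $x_n([-L,L])$ is a graph over a segment of the positive $x_1$-axis, and both of its endpoints lie on that axis. A given point lies on this curve for at most two values of $z_n$. After a small change of $z_n$ that preserves (5.2), the curve therefore avoids the zeros of $u_n$.

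Pass to a subsequence with $z_n\to z$, and let
$$\mathcal D=\big\{\xi+i\upsilon:\ |\xi|<L,\ \ -\tfrac12\phi(z,1-\xi^2/L^2)<\upsilon<0\big\}.$$
Its boundary consists of the segment $[-L,L]$ and a lower arc $\mathcal C$ from $-L$ to $L$.

For $\zeta=\xi+i\upsilon\in\overline{\mathcal D}$ we have $|\zeta^2-\xi^2|/L^2\le\varepsilon_0/2$. So (5.3) applies to $x_n(\zeta)/(R_ne^\xi)$, with room to spare. Hence there are a connected neighbourhood $\mathcal U$ of $\overline{\mathcal D}$ and a simply connected neighbourhood $\mathcal U_0\subset\mathcal U$ of the closed arc $\mathcal C$ such that, for large $n$, the function $G_n$ is holomorphic on $\mathcal U$ and
$$|G_n|\le e^{CR_n^2}\ \text{on }\mathcal U,\qquad|G_n|\le1\ \text{on }\mathcal U_0.$$
By (5.1) and (5.2),
$$\log|G_n(L)|=o(R_n^2),\qquad|G_n(0)|\ge e^{\delta R_n^2/4}.$$

*Step 3: many complex zeros.* We use compactness of subharmonic functions [H1, Theorem 4.1.9]. A subsequence of $R_n^{-2}\log|G_n|$ converges in $L^1_{\rm loc}(\mathcal U)$ to a subharmonic function $\varphi$, which dominates the pointwise upper limit.

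Thus $\varphi(0)\ge\delta/4$, $\varphi(L)\ge0$, and $\varphi\le0$ on $\mathcal U_0$. By the maximum principle, $\varphi=0$ on $\mathcal U_0$.

If $\varphi$ were harmonic in $\mathcal D$, it would then vanish on all of $\mathcal D$. A segment is not thin at its endpoint [R, §3.8], so we would get
$$\varphi(0)=\limsup_{\upsilon\uparrow0}\varphi(i\upsilon)=0,$$
a contradiction. Hence the measure $\Delta\varphi$ has positive mass in $\mathcal D$. This measure is the weak limit of $2\pi R_n^{-2}$ times the counting measures of the zeros of $G_n$. So $G_n$ has at least $cR_n^2$ zeros in a fixed compact subset of $\mathcal D$.

*Step 4: little winding on the lower arc.* On $\mathcal U_0$ we have $|G_n|\le1$, and $\log|G_n(L)|=o(R_n^2)$. Map $\mathcal U_0$ conformally to a disc, and apply Jensen's formula and the Borel–Carathéodory inequality (Landau's lemma). This gives, uniformly on a smaller neighbourhood of $\mathcal C$,
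$$\frac{G_n'}{G_n}(\zeta)=\sum_{j=1}^{J_n}\frac1{\zeta-\zeta_{n,j}}+o(R_n^2),\qquad J_n=o(R_n^2).$$
Perturb $\mathcal C$ slightly so that it avoids the zeros, keeping it a graph over $[-L,L]$ with the same endpoints. Along such a graph, each $\arg(\zeta-\zeta_{n,j})$ changes by at most $2\pi$. So $\arg G_n$ changes by $o(R_n^2)$ along $\mathcal C$.

*Step 5: real vortices.* By Steps 3 and 4 and the argument principle, $\arg G_n$ increases by at least $\pi cR_n^2$ as $\zeta$ runs along the real axis from $L$ to $-L$.

Close the corresponding real curve by the segment of the $x_1$-axis, on which $g_n>0$. The result is a positively oriented Jordan curve in $|x|<2e^LR_n$. The winding number of $g_n$ along it is at least $cR_n^2/2$. This winding number is the sum of the degrees of the enclosed zeros, which proves the proposition. ∎

## 6. The first vortex: proof of Theorem 2

We use the known collapse asymptotics ([GLY, Theorem 1.2]; see also [G, §2] and [LNR]). Along any sequence of ground states with $a\uparrow a^*$, the multiplier $\mu$ tends to $-\infty$, and
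$$\epsilon:=(-\mu)^{-1/2}\sim\mathrm{const}\cdot(a^*-a)^{1/4}.$$
Moreover, $u$ converges uniformly to $Q$ after rescaling, a magnetic translation to the maximum point of $|u|$, and a change of phase. By Theorem 8, that maximum point is $0$, and $u(0)>0$. Therefore
$$v(z):=\epsilon\sqrt a\,u(\epsilon z)\longrightarrow Q(z)\quad\text{uniformly on }\mathbb R^2 .\tag{6.1}$$

**The lower bound on $\mathcal V$.** If it failed, there would be ground states $u_n$ with $a_n\uparrow a^*$, and radii $R_n\ge n(a^*-a_n)^{-1/4}$, such that $\mathcal V(u_n,R_n)<R_n^2/n$. Since $\nu_n\sim\epsilon_n^{-2}$ and $u_n(0)\asymp\epsilon_n^{-1}$, this contradicts Proposition 9.

**The zero-free disc.** Suppose that along a sequence $a\uparrow a^*$ there are zeros $x$ of $u$ with $\epsilon|x|\to0$. Write $x=2\epsilon r\mathbf e$, where $r>0$ and $|\mathbf e|=1$. We may assume that $\mathbf e$ converges to some $\mathbf e_\infty$. By (6.1), $r\to\infty$, while $\tau:=\epsilon^2r\to0$.

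Kato's inequality gives $-\Delta|v|+|v|\le|v|^3$. By (6.1) and the comparison principle, $|v|\le Ce^{-2|z|/3}$. Thus $h=|v|^2v$ satisfies $|h|\le Ce^{-2|z|}$ and $h\to Q^3$.

Let $\mathsf K_t$ be the kernel of $e^{-tH}$. Substituting $t=\tau s$ in (4.2) gives
$$0=v(2r\mathbf e)=\int_0^\infty I(s)\,ds,\qquad I(s)=\tau e^{-rs}\int \mathsf K_{\tau s}(2\epsilon r\mathbf e,\epsilon z)\,h(z)\,dz.\tag{6.2}$$

*The range $|s-1|\ge\frac14$.* For $0\le\theta\le2$ we have $|h(z)|\le Ce^{-\theta\mathbf e\cdot z}$. The diamagnetic inequality $|\mathsf K_t(x,y)|\le e^{t\Delta}(x,y)$ then gives
$$|I(s)|\le Cr\,e^{-r(s-\theta^2s+2\theta)}.$$
Take $\theta=4/3$ for $s\le3/4$, and $\theta=4/5$ for $s\ge5/4$. These ranges contribute $O(re^{-2.05r})$ to (6.2).

*The range $|s-1|\le\frac14$.* By Mehler's formula for quadratic Hamiltonians [H2], for small $t$,
$$\mathsf K_t(x,y)=\frac{j(t)}{4\pi t}\exp\Big(-\frac{|x-y|^2}{4t}-B_t(x,y)\Big).$$
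Here $B_t$ is a quadratic form in $(x,y)$. Its coefficients and $j$ are holomorphic near $t=0$, and $j(0)=1$. Hence $I(s)=e^{-r\Psi(s)}\mathcal A(s)$, where
$$\Psi(s)=s+\frac1s+4\tau B_{\tau s}(\mathbf e,0),$$
$$\mathcal A(s)=\frac{j(\tau s)}{4\pi s}\int\exp\Big(\frac{\mathbf e\cdot z}s-\frac{|z|^2}{4rs}+O\big(\tau|z|+\tau|z|^2/r\big)\Big)h(z)\,dz .$$

On the complex disc $|s-1|\le\frac13$ we have $|1/s|\le\frac32$ and $\operatorname{Re}(1/s)\ge\frac34$. By dominated convergence, $\Psi$ and $\mathcal A$ are holomorphic there and converge uniformly:
$$\Psi\to s+\frac1s,\qquad\mathcal A\to\mathcal A_\infty(s)=\frac1{4\pi s}\int e^{\mathbf e_\infty\cdot z/s}\,Q(z)^3\,dz .$$
Note that $\mathcal A_\infty(1)>0$.

The function $\Psi$ has a critical point $s_*\to1$. Deform $[\frac34,\frac54]$ to the horizontal segment through $s_*$, together with two short vertical segments. The vertical segments contribute $O(e^{-2.04r})$. On the horizontal segment $\operatorname{Re}\Psi''\ge1$. The substitution $s=s_*+t/\sqrt r$ and dominated convergence show that its contribution is
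$$e^{-r\Psi(s_*)}\sqrt{\pi/r}\,\big(\mathcal A_\infty(1)+o(1)\big).$$
This term has modulus $e^{-(2+o(1))r}$, so it dominates all the other contributions. This contradicts (6.2).

Hence, for $a$ close to $a^*$, every zero of $u$ satisfies $|x|\ge c/\epsilon$. This completes the proof of Theorem 2. ∎
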